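# Semistable degenerations of sheaves and Hermitian–Yang–Mills connections at singular points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a torsion-free sheaf has a unique slope-semistable degeneration along any finitely generated valuation with normal graded ring, including irrational valuations. At every point of a non-collapsed polarized limit of Kähler–Einstein manifolds, this degeneration computes the vanishing orders of every Hermitian–Yang–Mills metric of polynomial growth. At a conical point, whose link may be singular and irregular, we prove that the tangent cone of the connection exists, is unique, and is determined algebraically. This extends the theorem of Chen and Sun from manifolds to singular spaces.

## 1. Introduction

### 1.1 Known results

Chen and Sun [CS1, CS2] proved that an admissible Hermitian–Yang–Mills (HYM) connection on a reflexive sheaf over a Kähler *manifold* has a unique tangent cone at each point, determined by the stalk of the sheaf. See also [JSW]. Kähler–Einstein spaces, however, are singular, and their tangent cones can have singular links and irrational Reeb fields [DS].

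Hada began to extend the algebraic half of the Chen–Sun theory to this setting. In [H1] he defined slope stability on such cones and constructed optimal degenerations along valuations with *discrete* value group. In [H2] he identified this stability with Sasakian stability and described its walls in the Reeb cone.

To my knowledge, no canonical degeneration was known for irrational valuations, and no general theorem related these degenerations to HYM metrics over a singular base. We address both problems.

### 1.2 The algebraic theorem

Let $(\mathcal O,\mathfrak m)$ be a Noetherian local domain over $\mathbb C$, with residue field $\mathbb C$ and fraction field $K$. Let $v$ be a real valuation centred at $\mathfrak m$ whose valuation ideals define the $\mathfrak m$-adic topology. Assume that $A=\operatorname{gr}_v\mathcal O$ is finitely generated and normal, of dimension $n\ge2$.

Let $M$ be a finitely generated torsion-free module of rank $r$. A *norm* on $M$ is a function on $M\otimes K$ of the form
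$$w\Big(\sum f_ie_i\Big)=\min_i\big(v(f_i)+c_i\big),$$
for real numbers $c_i$ and a basis $(e_i)$, which is then called orthogonal. The slope of a graded module is recalled in §2.

**Theorem A.** *There is a unique norm $w_M$ for which $\operatorname{gr}_{w_M}M$ is semistable of slope $0$. Every homomorphism $f:M\to M'$ satisfies $w_{M'}\circ f\ge w_M$.*

By [XZ], this applies to the minimizer of the normalized volume on any klt singularity.

### 1.3 The analytic theorems

Fix weights $a_i>0$ on $\mathbb C^N$. Put $\phi_\zeta(z)=(e^{a_i\zeta}z_i)$ for $\zeta\in\mathbb C$, and $U_R=\{\max|z_i|^{1/a_i}<R\}$.

A *Kähler cone* is a normal $\phi$-invariant variety $Y\subset \mathbb C^N$ with a Kähler form $\omega_Y=\frac i2\partial\bar\partial\rho^2$ on $Y_{\rm reg}\setminus0$. Here $\rho$ is continuous on $Y$, positive off $0$, and satisfies $\rho\circ\phi_\zeta=e^{\operatorname{Re}\zeta}\rho$.

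Let $(X,0)\subset\mathbb C^N$ be an analytic germ of dimension $n\geq 2$ whose weighted initial ideal defines a normal variety $W$. The weighted order is a valuation $v$ as in §1.2, with $A=\mathbb C[W]$. Let $\omega$ be a Kähler form on $X_{\rm reg}\setminus 0$ with bounded potential.

**Definition.** We call $(X,\omega)$ a *Donaldson–Sun germ* if there are $g_t\in GL_N$ commuting with $\phi$, with $g_{t+x}g_t^{-1}\to1$ locally uniformly in $x$ as $t\to\infty$, such that the spaces $X_t=g_t\phi_tX$ with metrics $e^{2t}\omega$ satisfy the following.

1. Every sequence $t_j\to\infty$ has a subsequence along which $g_tW$ converges in the multigraded Hilbert scheme to a Kähler cone $Y$. The convergence $X_t\to Y$ in $\mathbb C^N$ is also pointed measured Gromov–Hausdorff convergence, and the metrics converge smoothly on $Y_{\rm reg}\setminus0$.
2. On bounded sets, $X_t$ and $Y$ satisfy volume doubling and the $L^2$ Poincaré inequality for functions on the regular locus, with uniform constants.

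The germ is *conical* if $g_t=1$ and the limit metric on $Y=W$ does not depend on the subsequence. No rate of convergence is required.

Every point of a non-collapsed polarized Kähler–Einstein limit, in the sense of [DS], is a Donaldson–Sun germ. Condition 1 is [DS, §3], summarized in [Zh, §3]. Condition 2 holds on Ricci limit spaces. In this case $v$ minimizes the normalized volume [LX].

Conical germs include smooth points, all Kähler cones with smooth link, all tangent cones of the above limits, and the Kähler–Einstein metrics of [HS] and [Zh]. For singular links see also [CSz].

Let $E$ be a reflexive sheaf on $X$ with stalk $M$ at $0$. An *HYM metric* is a smooth metric $H$ on $E$ away from $\Sigma=\operatorname{Sing}X\cup\operatorname{Sing}E\cup\{0\}$ whose curvature satisfies $\Theta_H\wedge\omega^{n-1}=0$. A nonzero Einstein constant can be removed by a bounded conformal change.

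We call $H$ *tame* if local sections of $E$ and $E^*$ grow at most polynomially along $\Sigma$. Admissible HYM metrics on manifolds are tame [BS], and tame HYM metrics always exist locally (§7).

**Theorem B.** *Let $(X,\omega)$ be a Donaldson–Sun germ and $H$ a tame HYM metric on $E$. For every nonzero $s\in M$,*
$$\lim_{\delta\to0}\frac{\log\sup_{B_\omega(0,\delta)}|s|_H}{\log \delta}=w_M(s).$$

Put $F=\operatorname{gr}_{w_M}M$. Let $\operatorname{Gr}F$ be the sum of the torsion-free stable factors of a Jordan–Hölder filtration of $F$, and put $P=(\operatorname{Gr}F)^{**}$. An *HYM cone metric* on a graded module is a tame $\phi$-invariant HYM metric.

**Theorem C.** *Suppose moreover that the germ is conical. Let $Y^\circ\subset Y_{\rm reg}\setminus0$ be the locus where $\operatorname{Gr}F$ is locally free.*

1. *$P$ has an HYM cone metric $h$, unique up to graded automorphisms. As $t\to\infty$, the Chern connections of $(E,H)$ on $X_t$ converge to that of $(P,h)$, smoothly on $Y^\circ$ modulo gauge.*
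2. *Let $Z\not\subset\operatorname{Sing}Y$ be an irreducible subvariety of codimension two. Let $\Delta$ be a small complex $2$-disc transverse to $Z$ at a general point, and $\Delta_t$ the corresponding disc in $X_t$. The bubbling multiplicity along $Z$ is*
$$\lim_{t\to\infty}\frac1{8\pi^2}\Big(\int_{\Delta_t}\operatorname{tr}\Theta_H^2-\int_\Delta\operatorname{tr}\Theta_h^2\Big)=\operatorname{length}_Z(P/\operatorname{Gr}F).$$

**Corollary D.** *On a Kähler cone satisfying condition 2, a graded reflexive module of slope $0$ has an HYM cone metric if and only if it is polystable.*

For bundles on smooth links, Corollary D follows from [BH] and [H2]. We do not prove Theorem C for Donaldson–Sun germs that are not conical.

The proofs use no energy bound, monotonicity formula or Uhlenbeck compactness. The main analytic tool is a Liouville theorem for degenerate limits of HYM metrics (Proposition 4.3).

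## 2. Graded modules and norms

Write $A=S/I$, where $S=\mathbb C[z_1,\dots,z_N]$ and $\deg z_i=a_i>0$. Graded modules are finitely generated and $\mathbb R$-graded, and $F(c)_\lambda=F_{\lambda+c}$. With $\chi_F(\tau)=\sum\dim F_\lambda e^{-\lambda\tau}$, define
$$\chi_F(\tau)/\chi_A(\tau)=\operatorname{rk}F+\tau\deg F+O(\tau^2),\qquad \mu(F)=\deg F/\operatorname{rk}F .$$
This is the slope of [H1]. We use the following facts from [H1, §2] and [H2, §3.3].

- The degree is additive and depends only on $F$ in codimension one. Also $\deg F(c)=\deg F+c\operatorname{rk}F$ and $\deg\det F=\deg F=-\deg F^*$ for torsion-free $F$.
- For a torsion module $T$, $\deg T=\sum_{\operatorname{ht}\mathfrak p=1}\operatorname{length}_{\mathfrak p}(T)\deg(A/\mathfrak p)$. This is a fixed multiple of $\lim\lambda^{1-n}\dim T_{\le\lambda}$. We call $\deg(A/\mathfrak p)>0$ the degree of the divisor $V(\mathfrak p)$.
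- A homogeneous rational section of degree $\lambda$ of a rank one module $L$ has divisor of degree $\lambda+\deg L$.
- $\dim F_{\le\lambda}\sim\alpha\operatorname{rk}(F)\lambda^n$ for a constant $\alpha>0$.
- Harder–Narasimhan filtrations exist. A nonzero map $F\to F'$ of torsion-free modules forces $\mu_{\min}(F)\le\mu_{\max}(F')$.

Passing to an initial monomial ideal shows that all $\deg(A/\mathfrak p)$ lie in one finitely generated submonoid of $\mathbb R_{\ge0}$. So degrees of torsion modules form a discrete set.

A *frame* of $F$ is a maximal linearly independent set of homogeneous elements. The bounds in the next lemma depend on $A$ only through the weights and the Hilbert function.

**Lemma 2.1.** *Let $F$ be torsion-free of rank $r$.*

*(a) If $s_1,\dots,s_r$ is a frame, then $fF\subset\bigoplus As_i$ for some homogeneous $f\ne0$ whose degree is bounded in terms of $\deg F+\sum\deg s_i$.*

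*(b) Suppose $\mu_{\max}(F)\le c$ and $\dim F_{\le\lambda}\ge\theta(\lambda)$, where $\theta(\lambda)\sim\alpha r\lambda^n$. Then $F$ has a frame whose degrees are bounded in terms of $c$ and $\theta$.*

*Proof.* (a) The torsion module $F/\bigoplus As_i$ has bounded degree. So its divisor has boundedly many components $V(\mathfrak p)$, with bounded multiplicities and degrees. The weighted and ordinary degree filtrations of $S$ are linearly equivalent, so $V(\mathfrak p)\subset\mathbb C^N$ has bounded ordinary degree $d$. It is cut out set-theoretically by polynomials of degree at most $d$. Hence $\mathfrak p$ contains a nonzero homogeneous element of bounded degree. By normality, a product of bounded powers of these elements works.

(b) Nonzero elements of $F$ have degree at least $-c$. Suppose $s_1,\dots,s_k$ have been chosen, with $k<r$, and let $N$ be the saturation of their span. Since $\deg N\le kc$, part (a) gives $\dim N_{\le\lambda}\le k\dim A_{\le\lambda+c'}$ with $c'$ bounded. This is less than $\theta(\lambda)$ for some bounded $\lambda$. Choose $s_{k+1}\in F_{\le\lambda}\setminus N$. ∎

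We use the standard linear algebra of norms [Pa]. Two norms have a common orthogonal basis, so $d(w,w')=\sup|w-w'|$ is finite. A norm has an orthogonal basis adapted to any subspace, and induces norms on quotients, duals and exterior powers. A basis is orthogonal exactly when its initial forms are independent over the graded field $\operatorname{gr}_vK$.

**Lemma 2.2.** *Let $w$ be a norm and $F=\operatorname{gr}_wM$.*

*(a) $F$ is finitely generated and torsion-free of rank $r$. If the initial forms of $s_1,\dots,s_m$ generate $F$, then every $s\in M$ equals $\sum f_is_i$ with $v(f_i)+w(s_i)\ge w(s)$.*

*(b) If $F$ is free at a homogeneous prime $\mathfrak p$, then at $\mathfrak p$ the functor $\operatorname{gr}$ commutes with duals and with exterior powers modulo torsion. In particular this holds in codimension one.*

*(c) If $(e_i)$ is orthogonal for both $w$ and $w'$, then $\deg\operatorname{gr}_{w'}M=\deg F-\sum(w'(e_i)-w(e_i))$.*

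*Proof.* Scale an orthogonal basis so that $M\subset L=\bigoplus\mathcal Oe_i$. Then $F$ is a submodule of full rank of the free module $\operatorname{gr}_wL$. Successive approximation and the Artin–Rees lemma give the rest of (a).

For (b), let the initial forms of $s_1,\dots,s_r$ be a basis at $\mathfrak p$. Lift the relations expressing the other generators in this basis, and solve by Cramer's rule. This gives $f\in\mathcal O$ with $\operatorname{in}f\notin\mathfrak p$ and $fM\subset\bigoplus_{i\le r}\mathcal Os_i\subset M$. The assertion is clear for the free module in the middle, and so holds for $M$ at $\mathfrak p$.

For (c), note that $\dim(\operatorname{gr}_wL/F)_{\le\lambda}=\dim L/(M+L^{w>\lambda})$. A bounded change of $w$ does not affect the leading term, so $\deg(\operatorname{gr}_wL/F)$ is unchanged. Finally $\deg\operatorname{gr}_wL=-\sum w(e_i)$. ∎

## 3. Proof of Theorem A

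Put $\Phi(w)=\max\{\mu_{\max}(\operatorname{gr}_wM),-\mu_{\min}(\operatorname{gr}_wM)\}\ge0$. We must show that $\Phi$ has exactly one zero.

**Uniqueness and functoriality.** Let $f:M\to M'$ be nonzero, and let $w,w'$ be norms. The minimum $c$ of $w'(fs)-w(s)$ is attained on an orthogonal basis. So $f$ induces a nonzero map $\operatorname{gr}_wM\to(\operatorname{gr}_{w'}M')(c)$. If both graded modules are semistable of slope $0$, then $c\ge0$. Taking $f=\mathrm{id}$ gives uniqueness.

**Step 1: $\Phi$ can be decreased.** This is a continuous form of the elementary modifications in [La, CS1, H1].

Let $(F_b)$ be the Harder–Narasimhan filtration of $F=\operatorname{gr}_wM$, with slopes $\mu_1>\mu_2>\cdots$. Take an orthogonal basis whose initial forms are adapted to it. Define $w_\varepsilon$ by adding $\varepsilon\mu_b$ to the values on the $b$-th block.

Choose finitely many homogeneous generators of each $F_b/F_{b-1}$, and lift them to $M$. For small $\varepsilon>0$, the $w_\varepsilon$-initial form of each lift is its component in block $b$. Indeed, earlier blocks have been raised by more, and later blocks had strictly higher order. Thus
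$$\operatorname{gr}_{w_\varepsilon}M\supset\bigoplus_b(F_b/F_{b-1})(-\varepsilon\mu_b).$$
The two sides have equal degree by Lemma 2.2(c), so they agree in codimension one. Therefore
$$\Phi(w_\varepsilon)=(1-\varepsilon)\Phi(w),\qquad d(w,w_\varepsilon)=\varepsilon\Phi(w).\tag{3.1}$$

**Step 2: $\Phi$ is lower semicontinuous.** By duality it suffices to treat $\mu_{\max}$. Let $N\subset F$ have rank $k$. Choose nonzero wedges $\bar\sigma_1,\dots,\bar\sigma_m$ of homogeneous elements of $N$ that generate $D=\Lambda^kN/\text{torsion}$. Lift them to wedges $\sigma_a$ of elements of $M$. Since $D$ has rank one, there are $f_a\in K$ and $\delta>0$ with
$$w(\sigma_a-f_a\sigma_1)\ge w(\sigma_a)+\delta .$$

If $d=d(w,w')<\delta/2k$, then $\operatorname{in}_{w'}\sigma_a=\operatorname{in}f_a\cdot\operatorname{in}_{w'}\sigma_1$. These elements generate a copy of $D(c)$ with $|c|\le kd$. The decomposable vector $\operatorname{in}_{w'}\sigma_1$ defines a saturated submodule $N'\subset\operatorname{gr}_{w'}M$ of rank $k$. By Lemma 2.2(b), $D(c)\subset\det N'$. Hence $\mu(N')\ge\mu(N)-d$.

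**Step 3: each set $\{\Phi\le c\}$ is complete.** The space of all norms need not be complete, so this is the main step.

A Cauchy sequence $w_j$ in $\{\Phi\le c\}$ converges uniformly to an ultrametric function $w$ with $w(fs)=v(f)+w(s)$. By Step 2, it suffices to find a $w$-orthogonal basis.

The $w_j$ stay at bounded distance from a fixed norm. So Lemma 2.1(b) gives frames of $\operatorname{gr}_{w_j}M$ of uniformly bounded degree. Consequently there is one finite-dimensional $\mathbb C$-subspace $U\subset M$ that contains a $w_j$-orthogonal basis for every $j$.

Choose $e_1,\dots,e_k$ whose $w$-initial forms are a basis of $\operatorname{gr}_w(M\otimes K)$ over $\operatorname{gr}_vK$. They are orthogonal. Let $V_0$ be their $K$-span. Use a $\mathbb C$-basis of $U$ adapted to the filtration by $w$. It shows that, for some $\delta>0$, every $u\in U$ admits $u'\in V_0$ with $w(u-u')\ge w(u)+\delta$.

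Once $\sup|w_j-w|<\delta/2$, we have $\operatorname{in}_{w_j}u=\operatorname{in}_{w_j}u'\in\operatorname{gr}_{w_j}V_0$ for all $u\in U$. Since $U$ contains a $w_j$-orthogonal basis, $k=r$.

**Conclusion.** Apply Ekeland's variational principle to $\Phi$ on a nonempty set $\{\Phi\le c\}$. It gives $w$ such that $\Phi(w')\ge\Phi(w)-\frac12d(w,w')$ for all $w'$ in that set. By (3.1), $\Phi(w)=0$. ∎

## 4. A Liouville theorem on cones

### 4.1 Subharmonic functions

Let $u$ be subharmonic on $X_t$ or $Y$ away from an analytic set $\Sigma=\{f_1=\dots=f_m=0\}$ of codimension at least two. Put $\psi=-\log\sum|f_i|^2$. We use three facts.

- **(P1)** If $u\le C(1+|\psi|)$, then $u$ is locally bounded above.
- **(P2)** In that case $\sup_{U_1}u\le C\int_{U_2}u^+$, with $C$ independent of $u$ and $t$.
- **(P3)** On $Y$, the average over $U_R$ of a nonnegative superharmonic function is at most $C$ times its infimum there. The function need only be defined on a fixed dilate of $U_R$.

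To see these, note that $\psi\in W^{1,2}_{\rm loc}$ by the Chern–Levine–Nirenberg inequality, since the potential is bounded and $\operatorname{codim}\Sigma\ge2$. Cutoffs $\eta_k=\eta(\psi/k)$ therefore satisfy $\int(1+u^+)^2|\nabla\eta_k|^2\to0$. So the truncations $\max(u,-c)$ are weak subsolutions across $\Sigma$. Moser's estimates, which follow from doubling and the Poincaré inequality [BB, Ch. 8], give (P1)–(P3).

On $Y$, normalize Riesz measures so that the measure of $\log\rho$ gives $\{\rho<R\}$ mass $R^{2n-2}$. For a measure $m$, put $\vartheta(m,R)=R^{2-2n}m\{\rho<R\}$. For a divisor $D$, let $m_D$ be the measure given locally by the Riesz measure of $\log|f|$, where $f$ defines $D$.

**Lemma 4.1.** *(a) Let $u\not\equiv-\infty$ be subharmonic on $Y\setminus\Sigma$ and locally bounded above on $Y$, with Riesz measure $m$. If $u\le\kappa\log\rho+O(1)$ at infinity, then $\liminf_{R\to\infty}\vartheta(m,R)\le\kappa$.*

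*(b) For an effective analytic divisor $D$, $\vartheta(m_D,R)$ is nondecreasing in $R$. If $D$ is homogeneous, it equals $\deg D$.*

*Proof.* (a) By (P3), $u$ is locally integrable on $Y$. Test its truncations against radial functions and pass to the limit. The spherical mean $\bar u$ then satisfies $R\bar u'(R)\ge\vartheta(m,R)$, which gives the claim.

(b) The number $\vartheta(m_D,R)$ is Demailly's Lelong number of $D$ at radius $R$ for the weight $\log\rho$, divided by the Lelong number of $Y$. It is nondecreasing by [De].

It remains to show that the Lelong number of a homogeneous $d$-dimensional variety $Z$ is $\lim_{\tau\to0}\tau^d\chi_{\mathbb C[Z]}(\tau)$. By the comparison theorem of [De], we may replace $\rho$ by $\max|z_i|^{1/a_i}$. For integer weights, pull back by $z_i=y_i^{a_i}$ and use the equality of Lelong number and multiplicity. Rational weights follow by scaling. In general, $Z$ is homogeneous for rational weights arbitrarily close to $(a_i)$, and both sides are continuous in the weights. ∎

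### 4.2 Subharmonic seminorms

Let $L=g^{i\bar j}\partial_i\partial_{\bar j}$. Let $h$ be a locally bounded semipositive Hermitian form on a holomorphic bundle. For holomorphic sections $s$ we can write $L|s|_h^2=Q_h(s,\partial s)$. Here $Q_h$ is a distribution-valued Hermitian form on $1$-jets, linear in $h$.

Call $h$ *subharmonic* if $Q_h\ge0$. For smooth positive $h$, this says that the mean curvature is nonpositive. So HYM metrics are subharmonic. The condition is preserved by holomorphic bundle maps. It is also preserved by weak limits, even when the Kähler metrics vary and converge smoothly. Since $Lh\ge0$, a local bound on $h$ gives a local $W^{1,2}$ bound.

**Lemma 4.2.** *Let $h$ be subharmonic on a bundle $G$ over a connected Kähler manifold. Then $\ker h$ agrees almost everywhere with a saturated coherent subsheaf $N$. Let $k=\operatorname{rk}G/N$, and let $\sigma$ be a section of $\Lambda^kG$ with nonzero image in $\det(G/N)$. If $D_\sigma$ is the divisor of that image, then $\log|\sigma|_h$ is subharmonic with Riesz measure at least $m_{D_\sigma}$.*

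*Proof.* We localize the argument of Uhlenbeck and Yau [UY]. Work in a holomorphic frame. For smooth positive subharmonic $h$, the function $\log|\sigma|_h$ is subharmonic for every holomorphic multivector $\sigma$. Also, by [UY, Lemma 4.1],
$$L\operatorname{tr}h^\beta\ge\beta\,|h^{-\beta/2}\partial h^\beta|^2\qquad(0<\beta\le1).\tag{4.1}$$

For general $h$, both statements hold for $h_\varepsilon=h+\varepsilon I$. Indeed, by Friedrichs' commutator lemma, its mollifications have mean curvature bounded above by errors that tend to zero in $L^1_{\rm loc}$.

Letting $\varepsilon\to0$, each $\log|\sigma|_h$ is subharmonic or identically $-\infty$. Apply this to the principal minors. It follows that $h$ has constant rank $k$ almost everywhere, and that the logarithms of its nonzero eigenvalues are locally integrable.

For a cutoff function $\eta\geq 0$, (4.1) gives
$$\limsup_{\varepsilon\to0}\int\eta\,|h_\varepsilon^{-\beta/2}\partial h_\varepsilon^\beta|^2\le\int\frac{\operatorname{tr}h^\beta-k}{\beta}\,L\eta\le C,$$
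with $C$ independent of $\beta$. Let $\pi$ be the orthogonal projection onto $\ker h$. Since $\pi\,\partial h_\varepsilon^\beta=\varepsilon^{\beta/2}\pi h_\varepsilon^{-\beta/2}\partial h_\varepsilon^\beta$, we get $\pi\,\partial h^\beta=0$.

As $\beta\to0$, $h^\beta\to1-\pi$ weakly in $W^{1,2}_{\rm loc}$. Thus $\pi\,\partial\pi=0$, or equivalently $(1-\pi)\bar\partial\pi=0$. By the Uhlenbeck–Yau regularity theorem, which is local [UY, Po], a $W^{1,2}$ projection with this property defines a saturated coherent subsheaf.

Finally, where $N$ is a subbundle, $|\sigma|_h=|f|\,|\sigma'|_h$, with $f$ an equation of $D_\sigma$ and $\log|\sigma'|_h$ subharmonic. ∎

**Proposition 4.3.** *Let $G$ be a graded torsion-free module on $Y$, semistable of slope $0$. Let $h\ne0$ be a subharmonic seminorm on $G$ away from an analytic set of codimension at least two. Suppose that every homogeneous $s\in G$ satisfies*
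$$\sup_{U_R}|s|_h\le C_sR^{\deg s+c}\qquad(R\ge1).$$
*Then $c\ge0$. If the hypothesis holds for every $c>0$, then $\ker h$ is a saturated graded submodule of degree $0$.*

*Proof.* By Lemma 4.2 and Levi's extension theorem, $N=\ker h$ extends to a saturated analytic subsheaf on $Y$. Let $Q=G/N$, of rank $k\ge1$.

At the vertex, the grading defines a norm on $G$. This induces norms on $Q$ and $\det Q$. Let $Q_0$ be the image of $G$ in $\operatorname{gr}(Q\otimes K)$, where now $K=\operatorname{Frac}\mathcal O_{Y,0}$. It is a graded torsion-free quotient of rank $k$, so $\deg Q_0\ge0$.

Let $\sigma\in\Lambda^kG$ be homogeneous of degree $\lambda$, with nonzero image $[\sigma]\in\det Q$. Let $\lambda'\ge\lambda$ be the order of $[\sigma]$. Equality holds exactly when $\sigma$ has nonzero image in $\det Q_0$. The initial form $\sigma_0$ of $[\sigma]$ is a rational section of $\det Q_0$, whose divisor has degree $\lambda'+\deg Q_0$. We claim that
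$$\vartheta(m_{D_\sigma},R)\ge\lambda'+\deg Q_0\quad\text{for all }R.\tag{4.2}$$

Given a homogeneous prime divisor $D$, choose a homogeneous $\sigma'\in\Lambda^kG$ that generates $\det Q_0$ along $D$. Write $[\sigma]/[\sigma']=f/f'$ with $f,f'\in\mathcal O_{Y,0}$. Then $D_\sigma\ge\operatorname{div}f-\operatorname{div}f'$, and $\operatorname{in}f/\operatorname{in}f'=\sigma_0/\sigma'$.

The rescalings of $f$ and $f'$ converge to their initial forms. So any weak limit of $m_{\phi_tD_\sigma}$, as $t\to\infty$, is a positive measure that dominates $\operatorname{ord}_D(\sigma_0)\,m_D$ on $D$. Summing over $D$ and using Lemma 4.1(b) proves (4.2).

Now apply Lemma 4.1(a) to $\log|\sigma|_h$. We get
$$(\lambda'-\lambda)+\deg Q_0\le kc .$$
Both terms on the left are nonnegative, so $c\ge0$.

If this holds for all $c>0$, then $\deg Q_0=0$, and $\lambda'=\lambda$ for every such $\sigma$. So each homogeneous $\sigma$ that vanishes in $\det Q_0$ also vanishes in $\det Q$. These elements generically span a hyperplane of $\Lambda^kG$. Hence $Q$ and $Q_0$ have the same Plücker coordinates, and $N=\ker(G\to Q_0)$. ∎

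## 5. Proof of Theorem B

Let $w=w_M$ and $F=\operatorname{gr}_wM$. As $g_tW\to Y$, a fixed presentation of $F$ may have an unstable limit. The next proposition avoids this. It is trivial for conical germs, and we prove it in §5.3.

**Proposition 5.1.** *For some $\lambda_0$, there are homogeneous bases $(s_{a,t})_a$ of $F_{\le\lambda_0}$, of degrees $\lambda_a$, that generate $F$ and have the following properties.*

1. *The basis changes only at a sequence of times whose gaps tend to infinity, each time by a matrix from a fixed finite set.*
2. *As $t\to\infty$, every limit of the presentations $\bigoplus S(-\lambda_a)\to(g_t)_*F$ in the multigraded Quot scheme is a torsion-free semistable module $F'$ of slope $0$ on the limit cone $Y$.*

### 5.1 Rescaled frames

Fix a linear lifting $F_{\le\lambda_0}\to M$. Let $s_a^t$ be $e^{\lambda_at}$ times the lift of $s_{a,t}$, viewed as a section on $X_t$. Take $t_j\to\infty$ with limit $(Y,F')$.

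Let $q$ be a smooth point of $Y$ at which the first $r$ generators form a basis of $F'$. The relations expressing the other generators near $q$ are limits of relations in $(g_t)_*F$ of the same degrees. By Lemma 2.2(a), these lift to $M$ up to terms of strictly higher order. After rescaling, those terms have coefficients $O(e^{-\delta t})$, because $g_t^{\pm1}$ and the changes of basis are $e^{o(t)}$.

Solving the lifted relations shows that $s^t_1,\dots,s^t_r$ is a local basis of $E$ near $q$, and that the coefficients of all the $s_a^t$ converge to those in $F'$. The same argument for the equations of $X$ shows that $X_t$ is a holomorphic graph over $Y$ near $q$. In the conical case, all these convergences are exponentially fast.

### 5.2 The growth estimate

Put $m(t)=\max_a\sup_{X_t\cap U_1}|s_a^t|_H$. It is finite by (P1), since $\log|s|_H$ is subharmonic. We claim that $m(t)=O(e^{\varepsilon t})$ for every $\varepsilon>0$.

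If not, choose $t_j\to\infty$ with $e^{-\varepsilon t}m(t)\le2e^{-\varepsilon t_j}m(t_j)$ for all $t_0\le t\le t_j$. For each fixed $R\ge1$ and all large $j$,
$$\sup_{X_{t_j}\cap U_R}|s_a^{t_j}|_H\le C\,R^{\lambda_a-\varepsilon}m(t_j).$$
Here $C$ is independent of $R$, since at most one change of basis occurs in the relevant time interval.

In the bases of §5.1, a subsequence of $H/m(t_j)^2$ converges almost everywhere to a subharmonic seminorm $h$ on $F'$. If $h=0$, then measured convergence gives $\int_{U_2}|s_a^{t_j}|_H^2/m(t_j)^2\to0$ for all $a$, contradicting (P2). So $h\ne0$. This contradicts Proposition 4.3 with $c=-\varepsilon$, and proves the claim.

The ball $B_\omega(0,e^{-t})$ lies between two sets $X\cap U_R$ with $R=e^{-t+o(t)}$. By the claim and Lemma 2.2(a),
$$\sup_{B_\omega(0,e^{-t})}|s|_H\le e^{-w(s)t+o(t)}.$$
The same holds for $E^*$, whose canonical norm is the dual norm $w^*$ by Lemma 2.2(b).

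Choose $s'\in M^*$ with $v(\langle s,s'\rangle)=w(s)+w^*(s')$. The function $f=\langle s,s'\rangle$ has supremum $e^{-v(f)t+o(t)}$ on the ball, and $|f|\le|s||s'|$. This gives the matching lower bound for $s$. ∎

### 5.3 Proof of Proposition 5.1

We use the projective multigraded Hilbert and Quot schemes of [HSt]. In particular, submodules of a fixed graded free $S$-module with given Hilbert function are generated in bounded degree.

*Boundedness.* Let $A'$ be a normal quotient of $S$ with the Hilbert function of $A$. Let $F'$ be a torsion-free $A'$-module with the Hilbert function of $F$ and with bounded $\mu_{\max}$. By Lemma 2.1,
$$F'\subset\textstyle\bigoplus_{i=1}^r A'(c_i),\quad\text{with }(c_i)\text{ in a fixed finite set.}\tag{5.1}$$
Hence all such $F'$ that are semistable are generated in degrees at most some $\lambda_0$.

Let $\mathcal Z$ be the projective scheme of pairs $(A',\bigoplus A'(-\lambda_a)\twoheadrightarrow F')$ with these Hilbert functions. Let $\mathcal Z^\circ$ be the locus where $A'$ is normal, $F'$ is torsion-free and semistable, and the generators form a basis of $F'_{\le\lambda_0}$. The group $\Gamma=\prod_{\lambda\le\lambda_0}GL(F_\lambda)$ acts by change of basis.

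*Openness.* All conditions except semistability are open by the standard results on flat families. By Lemma 2.1(a), a torsion-free quotient of $F'$ of negative degree is the image of a matrix with entries of bounded degree. By generic flatness, such quotients have only finitely many Hilbert functions. Properness of the Quot scheme then shows that instability is a closed condition. So $\mathcal Z^\circ$ is Zariski open.

*Semistable reduction.* Consider a $\mathbb C[[x]]$-point of $\mathcal Z$ with generic point in $\mathcal Z^\circ$ and normal special cone. We claim that an element of $\Gamma(\mathbb C((x)))$ moves it into $\mathcal Z^\circ$. We follow Langton [La].

Embedding the generic module in a free one gives a flat graded model $\mathcal F_0$ with torsion-free special fibre. Suppose the special fibre $F_i$ of $\mathcal F_i$ is unstable. Let $N_i$ be its maximal destabilizing submodule, $Q_i=F_i/N_i$, and $\mathcal F_{i+1}\subset\mathcal F_i$ the preimage of $N_i$. There is an exact sequence
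$$0\to Q_i\to F_{i+1}\to N_i\to0 .$$
The pair $(\mu(N_i),\operatorname{rk}N_i)$ is lexicographically nonincreasing. It takes finitely many values, by (5.1) and the discreteness of degrees of torsion modules.

Suppose the process never stops. Then eventually $N_{i+1}\cap Q_i=0$, and the maps $N_{i+1}\to N_i$ and $Q_i\to Q_{i+1}$ are injective and bijective in codimension one. The $Q_i$ stabilize inside their common reflexive hull. Comparing Hilbert functions, so do the $N_i$.

For large $i$, put $\mathcal N=\bigcap_{j\ge i}\mathcal F_j$. It surjects onto $N_i$, since each graded piece of $\mathcal F_i$ is a finite module over a complete ring. The quotient $\mathcal F_i/\mathcal N$ has no $x$-torsion, since $N_{j+1}\cap Q_j=0$. So the generic fibre of $\mathcal N$ has the Hilbert function of $N_i$, contradicting generic semistability.

The process therefore stops, and boundedness gives the claim.

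*Choice of bases.* Let $\Psi:\mathcal Z^\circ\to[0,\infty)$ be a proper continuous semialgebraic function. Let $\mathcal K$ be a compact semialgebraic set of normal cones that contains $g_tW$ for all large $t$.

The function $\inf_{\gamma\in\Gamma}\Psi(\gamma z)$ is bounded on the part of $\mathcal Z^\circ$ over $\mathcal K$. Otherwise the curve selection lemma gives an analytic arc along which it tends to infinity. This contradicts semistable reduction, after truncating the change of basis to a Laurent polynomial. Let $b$ be a strict upper bound.

By compactness, finitely many elements of $\Gamma$ suffice to move any point of $\{\Psi\le b+2\}$ over $\mathcal K$ into $\{\Psi<b\}$. Start at a late time with $\Psi<b$. Keep the basis until $\Psi>b+1$ at an integer time, then apply one of these elements. Since $g_{t+x}g_t^{-1}\to1$, the presentations remain in the compact set $\{\Psi\le b+2\}$, and the gaps between changes tend to infinity. ∎

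## 6. Proof of Theorem C

If $F$ is strictly semistable, the eigenvalues of $H$ can drift apart at subexponential rates. We first construct sections that can follow this drift.

### 6.1 A finite-dimensional algebra

Call a graded bundle on $Y^\circ$ *good* if it has a filtration by graded subbundles with stable quotients of degree $0$. Thus $F|_{Y^\circ}$ is good.

*A saturated graded subsheaf $N$ of degree $0$ in a good bundle $G$ is a subbundle, and $N$ and $G/N$ are good.* By induction we may assume that $N$ is stable. Let $G_i$ be the first step of the filtration that contains $N$. Then $N\to G_i/G_{i-1}$ is a nonzero map of stable reflexive sheaves of equal slope, hence an isomorphism. So $G_i=G_{i-1}\oplus N$, which proves the assertion. It follows that morphisms of good bundles have constant rank.

We now use a Tannakian construction, in the spirit of [DM, §2]. For $p,q\in Y^\circ$, let $\mathcal B(p,q)$ be the space of linear maps $F_p\to F_q$ that carry $N_p$ into $N_q$ for every $m$ and every graded subbundle $N\subset F^{\oplus m}$ of degree $0$.

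Fix $p$, and put $V=F_p$ and $B=\mathcal B(p,p)$. Let $\mathcal B\subset\operatorname{Hom}(V,F)$ be the smallest graded subbundle of degree $0$ whose fibre at $p$ contains $\mathrm{id}$. Minimality gives:

$(*)$ A morphism from $\mathcal B$ to a good bundle vanishes if it kills $\mathrm{id}\in\mathcal B_p$.

Apply $(*)$ to $\sigma\mapsto\sigma(e)\bmod N$, for $e\in N_p$. This gives $\mathcal B_q\subset\mathcal B(p,q)$. Taking $N=\mathcal B$ gives the reverse inclusion. So $\mathcal B$ is a bundle of right $B$-modules.

**Lemma 6.1.** *Each $\mathcal B_q$ equals $\sigma B$ for an isomorphism $\sigma:V\to F_q$. For every finite-dimensional $B$-module $V'$, the bundle $F(V')=\mathcal B\otimes_BV'$ is good. Its graded subbundles of degree $0$ are exactly the $F(U)$, for submodules $U\subset V'$.*

*Proof.* Composition $\mathcal B(p,\cdot)\otimes\mathcal B(q,p)\to\mathcal B(q,\cdot)$ is a morphism of good bundles. It is surjective at $p$, hence at $q$. So $\mathrm{id}_{F_q}=\sum\sigma_i\tau_i$ with $\sigma_i\in\mathcal B(p,q)$ and $\tau_i\in\mathcal B(q,p)$.

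By the dual basis lemma, $\mathcal B_q$ is a projective $B$-module. Projective modules are rigid and $Y^\circ$ is connected, so $\mathcal B_q\cong B$. A generator $\sigma$ is invertible, because each $\sigma_i$ lies in $\sigma B$.

Thus $F(\cdot)$ is exact and $F(V)=F$. For a submodule $U\subset V$, the bundle $F(U)$ is the image of $\mathcal B\otimes_{\mathbb C}U\to F$, so it is good. Every simple $B$-module is a subquotient of the faithful module $V$, so every $F(V')$ is good.

Finally, let $N\subset F(V')$ have degree $0$ and let $e\in N_p$. By $(*)$, $\mathcal B\otimes e\subset N$. Hence $N_p$ is a submodule and $N=F(N_p)$. ∎

In particular, $P|_{Y^\circ}=F(V^{\rm ss})$, where $V^{\rm ss}$ is the semisimplification of $V$.

### 6.2 Norms on $V$

Choose homogeneous elements $\sigma_a\in\operatorname{Hom}(V,F)$, of degrees $\lambda_a$, that generate the saturated submodule defining $\mathcal B$. Lift them to maps $V\to M$. Let $\sigma_a^t$ be $e^{\lambda_at}$ times the lift, viewed on $X_t$. Define
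$$\nu_t(e)=\max_a\sup_{X_t\cap U_1}|\sigma_a^te|_H\qquad(e\in V).$$

Apply §5.2 to $E$ and $E^*$. In the bases of §5.1, it shows that $H$ and $H^{-1}$ are $e^{o(t)}$ locally on $Y^\circ$. Hence $\nu_t=e^{o(t)}|\cdot|$ uniformly on $V$, and exponentially small errors are negligible compared with $\nu_t$. For $b\in B$, each $\sigma_ab$ is an $A$-linear combination of the generators. Lifting these relations gives
$$\nu_t(be)\le C|b|\,\nu_t(e).\tag{6.1}$$

Near each point of $Y^\circ$, some constant combination $\sigma=\sum c_a\sigma_a$ is invertible. Then $\sigma^t=\sum c_a\sigma_a^t$ trivializes $E$ there. Up to errors $O(e^{-\delta t})$, the transition functions take values in $B$ and do not depend on $t$.

**Step 1.** *For every $\varepsilon>0$,*
$$\nu_t\le C_\varepsilon e^{\varepsilon(t-s)}\nu_s\qquad(t_0\le s\le t).\tag{6.2}$$

Suppose this fails. Trivially $\nu_{t+x}\le e^{Cx}\nu_t$ for $x\ge0$. So there are $e_j\in V$ and $t_j,x_j\to\infty$ with
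$$\nu_{t_j-x}(e_j)\le2e^{-\varepsilon x}\nu_{t_j}(e_j)\qquad(0\le x\le x_j).$$
Consider the local seminorms $\sigma b\mapsto|\sigma^{t_j}be_j|_H/\nu_{t_j}(e_j)$ on $\mathcal B$. They are locally bounded by (6.1), and a subsequence converges to a global subharmonic seminorm on $\mathcal B$. The limit is nonzero by (P2). This contradicts Proposition 4.3 with $c=-\varepsilon$.

Make the same construction for $E^*$, obtaining norms $\nu_t'$ on $V^*$. For a norm $\nu$, let $\det\nu$ be the volume of its unit ball raised to the power $-1/2$. Put $D_t=\det\nu_t\cdot\det\nu'_t$.

Given $t_j\to\infty$, John's theorem provides isomorphisms $k_j:\mathbb C^r\to V$ such that $\nu_{t_j}(k_je)$ is uniformly comparable to $|e|$. By (6.1), a subsequence of the representations $b\mapsto k_j^{-1}bk_j$ converges to a $B$-module $V'$. It has the same character as $V$, and therefore the same composition factors. The transition functions of the trivializations $\sigma^{t_j}k_j$ converge to those of $F(V')$.

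**Step 2.** *$D_t$ is bounded above.*

Otherwise choose $t_j$ with $D_{t_j}\to\infty$ and $D_t\le2D_{t_j}$ for $t\le t_j$. For $x\ge0$, (6.2) applied to $\nu'$ gives $\det\nu_{t_j-x}\le C_\varepsilon e^{r\varepsilon x}\det\nu_{t_j}$. Combined with (6.2) for $\nu$, this gives
$$\nu_{t_j-x}\le C_\varepsilon e^{2r\varepsilon x}\nu_{t_j}.\tag{6.3}$$

So in the trivializations $\sigma^{t_j}k_j$, a subsequence of $H$ converges almost everywhere to a subharmonic seminorm $h$ on $F(V')$. On the module generated by the $\sigma_a\otimes e$, it satisfies the hypothesis of Proposition 4.3 for every $c>0$. By Lemma 6.1, $\ker h=F(U)$ for a submodule $U$.

If $e\in U$, all the sections $\sigma_a\otimes e$ have $h$-length zero. By (P2), $\nu_{t_j}(k_je)\to0$, so $e=0$. Thus $h$ is nondegenerate almost everywhere.

In a basis from §5.1, it follows that $\det H/(\det\nu_{t_j})^2$ stays bounded away from zero at almost every point. After passing to a further subsequence, the same holds for $\det H^{-1}/(\det\nu'_{t_j})^2$. Multiplying the two shows that $D_{t_j}$ is bounded, a contradiction.

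**Step 3.** *Smooth subsequential convergence.*

Let $\sigma$ and $\sigma'$ be constant combinations, with bounded coefficients, of the generators for $E$ and $E^*$. The functions $f_t=\det\langle\sigma^t,\sigma'^t\rangle$ converge to the polynomial $f=\det\langle\sigma,\sigma'\rangle$. Finitely many such pairs give polynomials $f$ with no common zero on $Y^\circ$.

On $U_1$ we have $|\sigma^te|_H\le C\nu_t(e)$, and likewise for $\sigma'$. The product of the two Gram determinants is $|f_t|^2$. This shows that $D_t$ is bounded below. Together with Step 2, it also gives
$$C^{-1}|f_t|\,\nu_t(e)\le|\sigma^te|_H\le C\nu_t(e)\quad\text{on }X_t\cap U_1.\tag{6.4}$$

Since $D_t$ is bounded above and below, (6.3) now holds at all times. So along any sequence $t_j\to\infty$, both $H$ and $H^{-1}$ are locally bounded on $Y^\circ$ in the trivializations $\sigma^{t_j}k_j$. Such bounds imply bounds on all derivatives of an HYM metric [BS, Proposition 1]. A subsequence therefore converges smoothly to an HYM metric $h$ on $F(V')$. We call $(V',h)$ a *limit*.

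Apply (6.4) at time $t_j-\operatorname{Re}\zeta$, with the coefficients of $\sigma$ and $\sigma'$ rotated by $\phi_{i\operatorname{Im}\zeta}$. Using (6.2) and (6.3), we get
$$C_\varepsilon^{-1}e^{-\varepsilon|\operatorname{Re}\zeta|}|f||e|\le|\sigma\otimes e|_{\phi_\zeta^*h}\le C_\varepsilon e^{\varepsilon|\operatorname{Re}\zeta|}|e|\quad\text{on }Y^\circ\cap U_1.\tag{6.5}$$
The constants are the same for all limits. Note also that real dilates of limits are again limits.

### 6.3 Identification of the limits

We use a standard fact [Do]. If $h,h'$ are HYM metrics and $T=h^{-1}h'$, then $\log\operatorname{tr}T$ is subharmonic. If $\operatorname{tr}T$ is harmonic, then $T$ is parallel.

**Every limit is $\phi$-invariant.** Put
$$T_\zeta=h^{-1}\phi_\zeta^*h,\qquad u_\zeta=\operatorname{tr}T_\zeta+\operatorname{tr}T_\zeta^{-1}-2r\ge0 .$$
By (6.5), (P1) and (P2), $u_\zeta$ is bounded on $U_{1/2}$ by a constant independent of the limit. Applying this to dilates shows that $u_\zeta$ is bounded on $Y^\circ$. By (P3), $u_\zeta\circ\phi_x\to\sup u_\zeta$ in $L^1_{\rm loc}$ as $x\to+\infty$.

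Let $\hat h$ be a smooth subsequential limit of the dilates $\phi_x^*h$, each normalized as a limit. It satisfies (6.5), and its function $\hat u_\zeta$ is the constant $\sup u_\zeta$. Hence each $\hat T_\zeta$ is parallel, and in particular holomorphic.

For fixed $z\in Y^\circ$, the function $\eta\mapsto(\phi_\eta^*\hat T_\zeta)(z)$ is entire. By (6.5), it is $O(e^{\varepsilon|\operatorname{Re}\eta|})$ for every $\varepsilon>0$. So it is constant, by the Phragmén–Lindelöf principle.

It follows that $\hat T_{k\zeta}=\hat T_\zeta^k$ for $k\in\mathbb Z$. These powers of a positive endomorphism grow subexponentially in both directions, so $\hat T_\zeta=1$. Thus $\sup u_\zeta=0$, and $h$ is invariant.

**The underlying bundle is $P$.** Let $N\subset F(V')$ be a saturated graded subsheaf of rank $k$, with second fundamental form $\beta$. Let $\sigma$ be a nonzero wedge of $k$ homogeneous, locally bounded sections of $N$, of total degree $\lambda$.

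The function $\log|\sigma|_h-\lambda\log\rho$ is invariant and bounded above. The Riesz measure of $\log|\sigma|_h$ is $m_{\operatorname{div}\sigma}$ plus a positive multiple of $|\beta|^2\,dV$. So Lemma 4.1 gives
$$\deg N+c\int_{\rho<1}|\beta|^2\le0,\qquad c>0.\tag{6.6}$$
Every subbundle of degree $0$ is therefore a graded direct summand. Hence $V'$ is semisimple and $F(V')\cong P|_{Y^\circ}$. By (6.5), $h$ is tame.

**The metric is unique.** Let $h,h'$ be HYM cone metrics on $P$, and put $T=h^{-1}h'$. Then $\operatorname{tr}T$ is invariant and subharmonic. It is bounded by (P1), and hence constant by (P3). So $T$ is parallel, and $T^{1/2}$ is a graded holomorphic isometry between the two metrics.

Every sequence $t_j\to\infty$ thus has a subsequence converging to $(P,h)$. This proves part 1.

### 6.4 Bubbling multiplicities

Near a general point of $Z$, the sheaf $P$ is locally free, and $h^{\pm1}$ is bounded by (P1). So $h$ is a $W^{1,2}$ weak solution there, and is smooth by [BS, Proposition 1]. The disc $\Delta_t$ avoids $\operatorname{Sing}E$ for large $t$, since a reflexive sheaf on a manifold is locally free in codimension two.

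Let $\theta_j:P|_{\partial\Delta}\to E|_{\partial\Delta_{t_j}}$ be isomorphisms realizing the convergence in Step 3. By the Chern–Simons formula, the limit in part 2 is $-\operatorname{ch}_2$ of the difference class
$$[E,P,\theta_j]\in K(\Delta,\partial\Delta)\cong\mathbb Z .$$

We first find the homotopy class of $\theta_j$. Write $B=B_0\oplus\operatorname{rad}B$, with $B_0$ a semisimple subalgebra. The group $1+\operatorname{rad}B$ is contractible, so the structure group $B^\times$ of $\mathcal B$ reduces smoothly to $B_0^\times$. Representations of $B_0$ are rigid. So, after a correction tending to the identity, $k_j:V'\to V$ is $B_0$-linear.

We may take $\theta_j$ to be the induced smooth map $F(V')\to F$, followed by the identification of $F$ with $E$ from §5.1. Any two $B_0$-isomorphisms $V'\to V$ are homotopic. So $\theta_j$ is homotopic to the map given by a smooth splitting of the Jordan–Hölder filtration.

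Near a general point of $Z$, the torsion-free module $F$ has a resolution
$$0\to\mathcal O_Y^l\xrightarrow{\ \gamma\ }\mathcal O_Y^{l+r}\to F\to0 .$$
Lifting generators and relations as in §5.1 gives matrices $\gamma_t\to\gamma$ and surjections $\operatorname{coker}\gamma_t\to E$. These are isomorphisms. Indeed, $\gamma_t$ drops rank only in codimension at least two, so its cokernel is torsion-free of rank $r$.

The complexes $\gamma_t$ and $\gamma$ are homotopic through maps that are injective over $\partial\Delta$. The difference class is therefore
$$[F]-[P]=[\operatorname{Gr}F]-[P]=-\operatorname{length}_Z(P/\operatorname{Gr}F)\cdot[\text{point}].$$
Since $\operatorname{ch}_2[\text{point}]=1$, part 2 follows. ∎

## 7. Existence, and an example

**Tame HYM metrics exist locally.** Near $0$, choose maps $\mathcal O_X^m\twoheadrightarrow E\hookrightarrow\mathcal O_X^{m'}$. Let $H_+$ be the quotient metric and $H_-$ the subspace metric, scaled so that $H_-\le H_+$. Their mean curvatures are nonnegative and nonpositive respectively.

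Exhaust the complement of $\Sigma$ by compact domains with smooth boundary. On each, solve the Dirichlet problem for the HYM equation with boundary value $H_-$ [Do]. The maximum principle gives $r^{-1}H_-\le H\le rH_+$. A subsequence of the solutions converges to a tame HYM metric.

**Proof of Corollary D.** Let $F$ be polystable of slope $0$. Take $X=Y$, and a tame HYM metric on $F$ near the vertex. By uniqueness in Theorem A, the canonical norm is the one given by the grading, so $P=F$. Theorem C then supplies the cone metric. Conversely, the argument for (6.6) applies to any HYM cone metric, and gives polystability. ∎

**The analytic meaning of Hada's walls.** Give $\mathbb C^3$ a Kähler cone metric with weights $a_1\ge a_2\ge a_3$. Let $E$ have generators $e_1,e_2,e_3$ and the single relation $\sum z_ie_i=0$. By [H2, §5], $E$ is stable exactly when $a_1<a_2+a_3$.

In that range, every tame HYM metric gives $e_i$ the vanishing order $\frac12(a_1+a_2+a_3)-a_i$. The tangent connection is irreducible, and there is no bubbling.

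For $a_1\ge a_2+a_3$, take the norm with orthogonal basis $e_1,e_2$ and values $0,a_3$. It gives $\operatorname{Gr}F=A\oplus(z_2,z_3)$, so it is the canonical norm. The orders of $e_1,e_2,e_3$ are $0,a_3,a_2$. The tangent connection is flat, and bubbling of multiplicity one occurs along the $z_1$-axis.
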